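\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\def\C{\mathbb C}\def\Q{\mathbb Q}\def\Z{\mathbb Z}\def\P{\mathbb P}
\def\cE{\mathcal E}\def\cF{\mathcal F}\def\cG{\mathcal G}\def\cO{\mathcal O}
\def\cQ{\mathcal Q}\def\cT{\mathcal T}\def\cZ{\mathcal Z}
\def\fm{\mathfrak m}\def\fn{\mathfrak n}\def\fu{\mathfrak u}\def\fU{\mathfrak U}
\DeclareMathOperator{\dist}{dist}\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\gr}{gr}\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ch}{ch}\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Frac}{Frac}\DeclareMathOperator{\im}{im}

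\begin{document}
\title{Reflexive sheaves, admissible metrics and blow-ups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a resolution theorem for the admissible Hermitian metrics of Bando and Siu, and so for the Hermite--Einstein metrics of stable reflexive sheaves. Given a reflexive sheaf on a projective manifold, we construct a modification carrying a parabolic bundle with rational weights. Its monomial model metrics agree with every admissible metric, for every K\"ahler form, up to a power of the logarithm of the distance to the singular set. The singularities are arbitrary, and the logarithmic factor cannot be removed. The same result holds locally on any K\"ahler manifold.
\end{abstract}
\maketitle

\section{Introduction}

A stable reflexive sheaf on a compact K\"ahler manifold carries a singular Hermite--Einstein metric, by a theorem of Bando and Siu \cite{BS}. Such metrics occur at the boundary of moduli spaces of stable bundles \cite{Tian,GSTW}, and understanding their singularities is a basic problem of higher dimensional gauge theory. The sheaf can be made locally free by blowing up, and it remains stable for polarisations close to the pulled back one. Napame and Tipler \cite{NT} establish this for toric sheaves and adiabatic polarisations, and they propose their construction as a step towards resolving the metrics of Bando and Siu. Resolving the sheaf does not describe the metric, however, because the Hermite--Einstein metrics on the blow-up degenerate as the exceptional divisors shrink. In this paper we resolve the metric itself, with no assumption of symmetry and no restriction on the singularities.

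Let $\cE$ be a reflexive sheaf of rank $r$ on a K\"ahler manifold $(X,\omega)$, and let $\Sigma$ be the set where it is not locally free. A smooth Hermitian metric $H$ on $\cE|_{X\setminus\Sigma}$ is {\it admissible} if, locally on $X$, its curvature $F_H$ is square integrable and $\Lambda_\omega F_H$ is bounded. We set
$$L(x)=2+|\log\dist(x,\Sigma)|,$$
and we use the same letter for pullbacks of this function. Our main result is the following.

\begin{theorem}\label{theo:main}
Let $\cE$ be a reflexive sheaf of rank $r$ on a complex projective manifold $X$. There is a birational morphism $\pi:X'\to X$ from a projective manifold such that $D=\pi^{-1}(\Sigma)$ is a simple normal crossing divisor with the following property. Near each point of $D$ there are coordinates with $D=\{y_1\cdots y_e=0\}$, a holomorphic frame $v_1,\dots,v_r$ of $\pi^*\cE$ off $D$, and numbers $\alpha_{ij}\in\Q\cap[0,1)$, such that the metric
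$$\Big|\sum_jc_jv_j\Big|^2_{\rm mod}=\sum_j|c_j|^2\prod_{i\le e}|y_i|^{2\alpha_{ij}}$$
satisfies
\begin{equation}\label{eq:main}
L^{-C}\,|\cdot|^2_{\rm mod}\le|\cdot|^2_{\pi^*H}\le L^{C}\,|\cdot|^2_{\rm mod}
\end{equation}
near that point. This holds for every K\"ahler form $\omega$ and every admissible metric $H$ defined near the image of the point, with a constant $C$ depending on them.

If $X$ is an arbitrary K\"ahler manifold and $\cE$ carries an admissible metric, the same conclusion holds for a modification of a neighbourhood of any point of $X$.
\end{theorem}

The independence of $\omega$ and $H$ is a local statement of its own.

\begin{theorem}\label{theo:compare}
Let $H$ and $H'$ be metrics on a reflexive sheaf, admissible for K\"ahler forms $\omega$ and $\omega'$ respectively. Near each point of $\Sigma$ there is $C$ such that $L^{-C}H\le H'\le L^CH$.
\end{theorem}

\begin{rem}
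By \eqref{eq:main}, the sections of norm $O(\prod|y_i|^{\beta_i-\varepsilon})$ for all $\varepsilon>0$ form a locally free sheaf, with basis $\prod_iy_i^{\lceil\beta_i-\alpha_{ij}\rceil}v_j$. In the language of \cite{Moc}, these sheaves form a locally abelian parabolic bundle to which $H$ is adapted. It depends only on $\cE$ and $\pi$. On a common modification, its formation commutes with direct sums, duals and reflexive tensor products, because these operations preserve admissibility.
\end{rem}

In particular, all growth rates of an admissible metric exist and are rational.

\begin{cor}\label{cor:arcs}
Let $c$ be a germ of holomorphic arc with $c(t)\notin\Sigma$ for $t\ne0$. Let $s$ be a local section of $\cE$ that does not vanish identically along $c$ for $t\neq 0$. There is $\alpha\in\Q$ such that $\log|s(c(t))|_H=\alpha\log|t|+O(\log|\log|t||)$ for every $\omega$ and every admissible $H$.
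\end{cor}

The closest earlier work is that of Chen and Sun \cite{CS1,CS2,CS3}. They attach an algebraic tangent cone to any germ of reflexive sheaf. They prove that it determines the analytic tangent cone of an admissible Hermite--Einstein metric, as well as the rate of decay of sections on shrinking balls centred at the singular point. This leaves open the behaviour of the metric in the directions where the cone is singular or where curvature concentrates. Such directions can occur at an isolated singularity, and they always occur at a non-isolated one. Pointwise descriptions were known for special isolated singularities, such as sums of cones over stable bundles \cite{JSW}. See also \cite{Li} for a construction of bubbling examples, and \cite{Chen} for an algebraic study of bubbles in rank two. Theorem \ref{theo:main} covers all directions at once. For sums of cones over stable bundles, the conclusion of \cite{JSW} is finer than ours.

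\begin{rem}
The model can be computed. Let $\cE$ be the cokernel of $(z_1,z_2,f):\cO\to\cO^3$, where $f(z_3,\dots,z_n)\neq0$ vanishes to order at least two at the origin. We show in Section \ref{sec:examples} that the model is the quotient of the metric $\mu\cdot\mathrm{diag}(\lambda^2,\lambda^2,1)$, where
\begin{equation}\label{eq:example}
\lambda=\max\big(|z_1|,|z_2|,|f|^{1/2},|df|\big),\qquad
\mu=\max\big(|z_1|/\lambda,\,|z_2|/\lambda,\,|f|/\lambda^2\big).
\end{equation}
The case $f=z_3^2$ shows that $L^C$ cannot be replaced by a constant. We do not determine the best exponent $C$, and we do not claim that $\pi$ is an isomorphism over $X\setminus\Sigma$.
\end{rem}

The proof looks at balls centred at a regular point $x$ close to $\Sigma$. As the radius decreases, the sheaf resembles a succession of semistable cones. We construct these cones, and the radii at which they change, over an arbitrary algebraically closed valued field with residue field $\C$, and we prove that the process stops. A Schwarz lemma then controls the metric across each range of radii. This gives an almost orthonormal frame at $x$ that depends algebraically on $x$. By compactness finitely many such frames suffice, and Hironaka's theorem monomialises them.

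The picture of successive cones is suggested by bubbling theory, as in \cite{Sun}. The passage from valuations to a modification by compactness goes back to Zariski, and is used by Kedlaya \cite{Ked} for meromorphic connections.

\subsection*{Organisation and conventions}
We assume $n=\dim X\ge3$, since otherwise $\cE$ is locally free. We write $m=r!$ and $\P=\P^{n-1}$. Stability means slope stability, and $\Delta$ has the sign of $\sum\partial_j\bar\partial_j$. Section \ref{sec:background} collects background material. Section \ref{sec:algebra} contains the algebraic construction and Section \ref{sec:analysis} the analytic estimate. The results above are proved in Section \ref{sec:proof}, which ends with examples.

\section{Background}\label{sec:background}

\subsection{Admissible metrics}
We use the following results of Bando and Siu.

\begin{theorem}[{\cite[Theorems 1--3]{BS}}]\label{theo:BS}\
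\begin{enumerate}
\item Local sections of a reflexive sheaf have locally bounded norm for any admissible metric.
\item On a compact K\"ahler manifold every reflexive sheaf has an admissible metric. It has an admissible Hermite--Einstein metric if and only if it is polystable.
\item A Hermite--Einstein bundle with $L^2$ curvature, defined off a closed set of finite Hausdorff measure in real codimension four, extends to a reflexive sheaf with an admissible metric.
\end{enumerate}
\end{theorem}

Apply (1) to $\det\cE$ and its dual. In a local trivialisation of $\det\cE$, the norm $|s_1\wedge\dots\wedge s_r|_H$ is then comparable to $|\det(s_1,\dots,s_r)|$. We also recall that a holomorphic section $s$ of a Hermitian bundle with curvature $F$ satisfies
\begin{equation}\label{eq:bochner}
\Delta_\omega\log|s|^2\ge-C_n|\Lambda_\omega F|.
\end{equation}
For functions that are locally bounded above, such inequalities extend across proper analytic subsets.

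We need Uhlenbeck compactness in the following form \cite{Nak,Tian}; see also \cite[Section 3]{GSTW}.

\begin{theorem}\label{theo:Uhl}
Let $\cQ_\nu$ be the reflexive hulls of a sequence of stable sheaves of rank $r$ and slope $a$ on $\P$, taken from a flat family over a variety. Equip them with admissible Hermite--Einstein metrics. Then a subsequence converges smoothly, up to unitary gauge and off a closed set of finite measure in real codimension four, to a polystable reflexive sheaf of rank $r$ and slope $a$ with its admissible Hermite--Einstein metric.
\end{theorem}

Indeed, the energies are bounded in terms of Chern numbers \cite{BS,SW}. The singular sets have bounded degree, so they subconverge to an algebraic set of codimension at least two. The compactness theorem for smooth connections applies on its complement, and Theorem \ref{theo:BS} applies to the limit.

\subsection{Cones}
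Let $k\supset\C$ be an algebraically closed field and $S=k[z_1,\dots,z_n]$. A {\it cone} is a nonzero, finitely generated, torsion-free, $\Q$-graded $S$-module $G$. For $a\in[0,1)$ let $\cG_a$ be the sheaf on $\P$ associated with $\bigoplus_{j\in\Z}G_{a+j}$.

\begin{defn}
A cone is {\it semistable} if every nonzero $\cG_a$ is semistable of slope $a$. It is {\it stable} if, in addition, only one $\cG_a$ is nonzero and this sheaf is stable. We set
$$\Theta(G)=\sum_a\big(\tfrac12a^2\rk\cG_a-\ch_2(\cG_a)\big)\in\Q.$$
\end{defn}

\begin{lem}\label{lem:cones}
Let $G$ be a semistable cone of rank $r$.
\begin{enumerate}
\item Its degrees lie in $\frac1m\Z_{\ge0}$, and $(\bigwedge^rG)^{\vee\vee}\simeq S$ as graded modules.
\item Elements of $G_0$ that are independent over $k$ are independent over $S$.
\item $\Theta(G)\in\frac1{2m}\Z_{\ge0}$.
\item A nonzero graded map from a stable cone to $G$ is injective.
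\end{enumerate}
\end{lem}

\begin{proof}
Points (1) and (4) follow by comparing slopes, and (3) is Bogomolov's inequality \cite{HL}. For (2), take a maximal $S$-independent family in $G_0$. Its wedge product is a nonzero section of the determinant of its saturation in $\cG_0$. This line bundle has degree at most zero, so it is trivial. By Cramer's rule the family spans $G_0$ over $k$.
\end{proof}

Fix weights $d_1,\dots,d_N\in\frac1m\Z_{\ge0}$ and let $V=\bigoplus Se_i$ with $\deg e_i=d_i$. The letter $I$ denotes a set of $r$ indices, and $d_I=\sum_{i\in I}d_i$. A {\it Pl\"ucker vector} $\gamma=(\gamma_I)$ is a nonzero alternating $r$-form on $V$ satisfying the Pl\"ucker relations. Its radical $\rad\gamma$ consists of the elements whose contraction with $\gamma$ vanishes. The module $G(\gamma)=V/\rad\gamma$ is torsion-free of rank $r$. Every such quotient comes from a vector with coprime entries, and the alternating $r$-forms on it are the polynomial multiples of that vector.

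Let $\cZ$ be the complex variety of Pl\"ucker vectors with each $\gamma_I$ homogeneous of degree $d_I$ (so $\gamma_I=0$ if $d_I\notin\Z$). We call $\gamma\in\cZ(k)$ {\it good} if $G(\gamma)$ is a semistable cone. By Lemma \ref{lem:cones}(1), good vectors have coprime entries, and every semistable cone of rank $r$ that is a graded quotient of $V$ comes from a good vector.

\begin{lem}\label{lem:open}
A good point of $\cZ(\C)$ has a Zariski neighbourhood all of whose geometric points are good.
\end{lem}

\begin{proof}
By the Mehta--Ramanathan theorem \cite{HL}, there is a smooth curve $\Gamma\subset\P$ that avoids $\{\gamma=0\}$ and on which the $\cG_a$ are semistable. Consider the pairs $(\gamma',g)\in\cZ\times\mathrm{PGL}_n$ such that $g\Gamma$ avoids $\{\gamma'=0\}$ and the sheaves of $G(\gamma')$ restrict to semistable bundles of slope $a\deg\Gamma$ on $g\Gamma$. They form an open set. For $\gamma'$ in its projection, the general translate of $\Gamma$ has these properties, so $G(\gamma')$ is semistable.
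\end{proof}

\subsection{Ultrapowers}\label{sec:ultra}
Let $\fU$ be an ultrafilter on a set of parameters $x$. Let $\widehat K$ be the field of complex functions of $x$, two functions being identified when they agree on a member of $\fU$. It is algebraically closed. Whenever $\fU$ is fixed, inequalities are understood to hold on a member of $\fU$, and constants do not depend on $x$.

The bounded elements form a valuation ring $\widehat O$ with maximal ideal $\widehat\fm$. Its residue map is the limit along $\fU$, with values in $\C$. For a real element $T\ge2$ of $\widehat K$, set
$$O_T=\{a:|a|\le T^C\text{ for some }C\},\qquad\fm_T=\{a:|a|\le T^{-C}\text{ for all }C\}.$$
Then $O_T\supset\widehat O$ is a valuation ring with maximal ideal $\fm_T\subset\widehat\fm$. A valuation ring of an algebraically closed field is Henselian and has algebraically closed residue field. In particular, $O_T$ contains a field $k\supset\C$ that maps isomorphically onto $O_T/\fm_T$.

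\section{Successive tangent cones}\label{sec:algebra}

\subsection{The tangent cone of a module}
We first restate the existence theorem of \cite{CS2} in terms of filtrations. Let $(A,\fn)$ be the analytic or algebraic local ring of a smooth point, with coordinates $z_1,\dots,z_n$.

\begin{lem}\label{lem:CS}
Let $F$ be a finitely generated torsion-free $A$-module of rank $r$, with a map $\det:\bigwedge^rF\to A$ that is onto in codimension one. There is a decreasing filtration $F^{\ge q}=\{\nu\ge q\}$, with $\nu(fs)=\ord f+\nu(s)$, such that $\gr_\nu F$ is a semistable cone of rank $r$. If the classes of $s_i\in F^{\ge d_i}$ in degree $d_i$ generate $\gr_\nu F$, then:
\begin{enumerate}
\item $F^{\ge q}=\sum_i\fn^{\lceil q-d_i\rceil}s_i$, and every homogeneous relation among the classes is the lowest degree part of a relation among the $s_i$;
\item $\det(s_I)=\gamma_I+(\text{terms of degree}>d_I)$, where $\gamma$ is good and $G(\gamma)=\gr_\nu F$.
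\end{enumerate}
\end{lem}

\begin{proof}
The $F^{\ge q}$ will have finite colength, so by faithful flatness we may take $A=\C\{z\}$. Let $D_0\simeq\P$ be the exceptional divisor of the blow-up of the origin. By \cite[Theorem 1.4(I)]{CS2}, finitely many Hecke transforms along $D_0$ turn the reflexive pullback of $F$ into a reflexive sheaf $\widehat\cF$ whose restriction to $D_0$ has Harder--Narasimhan slopes $\mu_1>\dots>\mu_b>\mu_1-1$. Let $\cQ_j$ be the corresponding quotients.

If $s$ has order $l$ along $D_0$, its leading term is a section of $\widehat\cF|_{D_0}(l)$. If the $j$-th step of the Harder--Narasimhan filtration is the first one containing it, put $\nu(s)=l+\mu_j$. This defines a filtration, and $\gr_\nu F$ embeds in $\bigoplus_{j,l}H^0(\cQ_j(l))$. So $\gr_\nu F$ is torsion-free and finitely generated. For $F^{\vee\vee}$ the embedding is onto in large degree, by Serre vanishing. The quotient $\gr_\nu F^{\vee\vee}/\gr_\nu F$ is killed by the initial ideal of the annihilator of $F^{\vee\vee}/F$, which has height at least two. Hence $\gr_\nu F$ is a semistable cone of rank $r$.

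Embedding $F$ in a free module and using the Artin--Rees lemma gives $F^{\ge q}\subset\fn^{\lceil q\rceil-c}F$ for some $c$. The formula in (1) follows by successive approximation and Krull's intersection theorem. It implies the statement on relations.

For (2), take $r$ elements with $S$-independent classes and with orders $l_i$. After division by $z_1^{l_i}$, they form a basis of $\widehat\cF$ at the generic point of $D_0$. The map $\det$ identifies $\det\widehat\cF$ with $\cO(-cD_0)$, where $c=\deg\widehat\cF|_{D_0}=\sum\mu_j\rk\cQ_j$. So the order of their determinant is the sum of their values of $\nu$. Expanding in this basis shows that $\ord\det(s_I)\ge d_I$, and that the parts of degree $d_I$ define a nonzero alternating form on $\gr_\nu F$.
\end{proof}

\subsection{Passing to the next scale}
Let $K$ be an algebraically closed field with a valuation $v$ of arbitrary rank. Assume that the valuation ring $(O,\fm)$ contains $\C$ and has residue field $\C$. A bar denotes coefficientwise reduction. Powers $t^q$ with $q\in\frac1m\Z$ are defined by choosing an $m$-th root of $t$. In the rest of this section $S=\C[z]$.

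\begin{defn}
A {\it system} is a family $s=(s_1,\dots,s_N)$ that generates $K[[z]]^r$ and whose minors $p_I=\det(s_I)$ lie in $O[[z]]$. Its {\it relations} are the $g\in O[[z]]^N$ with $\sum g_is_i=0$. We put $v(s)=\min_Iv(p_I(0))$, and call $s$ {\it final} if $v(s)=0$.

A system is {\it prepared}, with weights $d_i$ and good vector $\gamma\in\cZ(\C)$, if:
\begin{itemize}
\item[(P1)] $\bar p_I=\gamma_I+(\text{terms of degree}>d_I)$;
\item[(P2)] every homogeneous element of $\rad\gamma$ is the lowest degree part of the reduction of a relation.
\end{itemize}
Its {\it cone} is $G(\gamma)$.
\end{defn}

The next proposition finds the first scale at which a prepared system stops looking like its cone.

\begin{prop}\label{prop:step}
Let $s$ be prepared and not final. After a change of generators by a matrix in $\mathrm{GL}_N(O[z])$ congruent to the identity modulo $\fm$, there is $\lambda\in\fm\setminus\{0\}$ such that $s'_i(z)=\lambda^{-d_i}s_i(\lambda z)$ is a system, with minors $p'_I$, and:
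\begin{enumerate}
\item $\bar p'_I=\gamma_I+(\text{terms of degree}<d_I)$, and $v(s')\le v(s)-v(\lambda)/m$;
\item every element of $\rad\bar p'$ is the reduction of a relation of $s'$;
\item the filtration of $F=G(\bar p')$ by the images of the $V_{\le q}$ has graded module $G(\gamma)$;
\item this filtration is not induced by any grading of the $S$-module $F$.
\end{enumerate}
\end{prop}

\begin{proof}
{\it Step 1: the change of generators.} Put $R=\rad\gamma$. Choose $q_0$ such that $R^\circ=R_{\le q_0}$ generates $R$, and let $Q$ be a graded complement of $R^\circ$ in $V_{\le q_0}$. Consider the finite dimensional graded spaces
$$\fu=\mathrm{End}_S(V)_{<0},\qquad W=\mathrm{Hom}_\C(R^\circ,Q)_{<0}.$$
Define a graded map $\partial:\fu\to W$ by $\partial\xi=\mathrm{pr}_Q\circ\xi|_{R^\circ}$. Choose graded complements $\fu_1$ of $\ker\partial$ and $W_1$ of $\im\partial$.

By (P2) there is an $O$-linear map $\ell$ from $R^\circ\otimes O$ to the relations, such that $\bar\ell(g)=g+(\text{higher terms})$ for homogeneous $g$. For $\xi\in\fu\otimes\fm$, truncate $(1+\xi)\ell$ at degree $q_0$. Let $\alpha(\xi)$ and $\beta(\xi)$ be its components in $R^\circ$ and $Q$. Modulo $\fm$, both $\alpha-1$ and $\beta$ strictly raise degrees. So $\alpha$ is invertible, and the negative degree part $b(\xi)$ of $\beta\alpha^{-1}$ lies in $W\otimes\fm$.

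The function $b$ is rational with unit denominator. Modulo $\fm$, its differential at $0$ sends a homogeneous $\xi$ to $\partial\xi$ plus terms of higher degree. The composite of $b|_{\fu_1}$ with the projection to $\im\partial$ therefore has invertible differential modulo $\fm$. By Hensel's lemma there is $\xi\in\fu_1\otimes\fm$ with $b=b(\xi)\in W_1\otimes\fm$.

Replace $s$ by $s\circ(1+\xi)^{-1}$. It is still prepared, with the same $\gamma$ and the same $v(s)$. For $g\in R^\circ$ homogeneous of degree $q$ we now have the relation
\begin{equation}\label{eq:rel}
(1+\xi)\ell(\alpha^{-1}g)=g+b(g)+g'+g''.
\end{equation}
Here $g'$ has degree $q$ and coefficients in $\fm$, and $g''$ has only terms of degree greater than $q$.

{\it Step 2: the minimum $v(s)$ is attained at some $I$ with $d_I>0$.} Take any $I$ attaining it. In the basis $s_I(0)$ of $K^r$, all the vectors $s_j(0)$ have coordinates in $O$. Let $w_j\in\C^r$ be their reductions. If $w_j\ne0$ for some $j$ with $d_j>0$, complete $w_j$ to a basis among the $w_i$, and we are done.

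Otherwise, $e_j\mapsto w_j$ maps $V_0$ onto $\C^r$. This map kills $R_0$, by (P2) evaluated at $z=0$. Thus $\dim G(\gamma)_0\ge r$, and some $\gamma_I$ is a nonzero constant by Lemma \ref{lem:cones}(2). Then $s$ is final, which we excluded.

{\it Step 3: the scale.} For $t\in\fm\setminus\{0\}$, the family $t^{-d_i}s_i(tz)$ has minors $p^t_I=t^{-d_I}p_I(tz)$. It satisfies the relation obtained from \eqref{eq:rel} by multiplying the part of degree $q'$ by $t^{q'-q}$. Write $b=\sum_{j>0}b_j$, with $b_j$ of degree $-j$.

By Step 2 some $p_I$ has a nonzero term of degree less than $d_I$. By (P1) all such terms have coefficients in $\fm$. So we can choose $t\in\fm$ such that $p^t$ is integral and $\bar p^t$ is the sum of $\gamma$ and nonzero terms of lower degree. This is not a polynomial multiple of $\gamma$, so its radical does not contain $R$. Hence the $t^{-j}b_j$ do not all lie in $W\otimes\fm$, since otherwise the rescaled relations would reduce to the $g$.

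It follows that $b\ne0$. Choose $\lambda\in\fm$ such that the $\lambda^{-j}b_j$ are integral and the reduction $\bar b\in W_1$ of their sum is nonzero. Then $v(\lambda)\le v(t)$, so $s'$ is a system. Together with Step 2, this gives (1).

Put $R'=\rad\bar p'$. It contains the elements $g+\bar b(g)$, which are reductions of relations. The module of top degree parts of $R'$ therefore contains $R$. It has the same rank as $R$, and $V/R$ is torsion-free, so it equals $R$. This proves (3). It also shows that the $g+\bar b(g)$ generate $R'$, which proves (2).

{\it Step 4: proof of} (4). Suppose that such a grading exists. Replacing the image of each $e_i$ by its component of degree $d_i$, we get $u\in1+\fu$ such that $u^{-1}R'$ is graded. Then $R'=uR$, so $uR^\circ$ is the graph of $\bar b$. In particular $u\ne1$. Write $u=1+\xi+\cdots$, where $\xi\ne0$ has degree $-j$ and the dots have lower degree. Among all $u\in1+\fu$ with $uR=R'$, choose one with $j$ maximal.

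If $\partial\xi=0$, then $\xi R\subset R$, and $u\exp(-\xi)$ contradicts this choice. So $\partial\xi\neq0$. But $\partial\xi$ is the component of $\bar b$ of degree $-j$, so it lies in $W_1\cap\im\partial=0$, a contradiction.
\end{proof}

The entries of $\bar p'$ are coprime, because those of $\gamma$ are. We can thus apply Lemma \ref{lem:CS} to $F$ at the origin. Choose $S$-linear combinations of the generators of $F$ whose classes generate $\gr_\nu F$. Adjoin the same combinations of the $s'_i$ to $s'$. Give each generator the weight $\nu$ of its image in $F$, or the weight $0$ if this image vanishes. By Lemma \ref{lem:CS} and Proposition \ref{prop:step}(2), the result is a prepared system $s^+$ with cone $\gr_\nu F$, and $v(s^+)=v(s')$. We call it a {\it successor} of $s$.

\subsection{Termination}
The following lemma is an algebraic counterpart of the monotonicity of the Yang--Mills density. Let $F$ be as above. Write $G=G(\gamma)$ for the graded module of its degree filtration, and $G^+=\gr_\nu F$. Both modules are torsion-free, so both filtrations extend to $F\otimes\Frac S$.

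\begin{lem}\label{lem:mono}
We have $\Theta(G^+)\le\Theta(G)$. If equality holds, $F^{\vee\vee}$ has a grading that induces both filtrations.
\end{lem}

\begin{proof}
Pull back by $z_i=u_i^m$ and multiply degrees by $m$. Let $\varphi$ be the induced endomorphism of $\P$. A semistable cone becomes a $\Z$-graded one, with sheaf $\bigoplus\varphi^*\cG_a(-ma)$, and $\Theta$ is multiplied by $m^2$. A grading inducing both filtrations is unique, so it is invariant under the Galois group and descends. We may therefore assume that all degrees are integers.

Let $Y$ be the blow-up of $\P^n\supset\C^n$ at the origin and $p:Y\to\P$ its ruling. Let $D_0$ be the exceptional divisor and $D_\infty$ the hyperplane at infinity. Put $h=p^*c_1(\cO(1))=D_\infty-D_0$. The Rees modules of the two filtrations extend $F|_{\C^n\setminus0}$ to a torsion-free sheaf $\cF$ on $Y$. Its restrictions to $D_\infty$ and $D_0$ are the sheaves of $G$ and $G^+$. The filtrations are given by the order of pole along $D_\infty$ and the order of vanishing along $D_0$. Thus $c_1(\cF)=0$ and
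$$\Theta(G)-\Theta(G^+)=-\ch_2(\cF)\cdot h^{n-2}.$$

Let $\cF_1\subset\dots\subset\cF_b=\cF$ be the saturated filtration inducing the Harder--Narasimhan filtration on the generic fibre of $p$. Its quotients $\cQ_i$ have splitting type $\cO(a_i)^{r_i}$, with $a_1>\dots>a_b$. Write $c_1(\cQ_i)=r_i(x_iD_\infty-y_iD_0)$. Then $x_i$ and $y_i$ are the slopes of $\cQ_i$ on $D_\infty$ and $D_0$, and $a_i=x_i-y_i$.

The sheaf $\cQ_i(-(a_i+1)D_\infty)$ has zero direct image. Its $R^1p_*$ is a torsion sheaf, of some degree $\varepsilon_i\ge0$. Grothendieck--Riemann--Roch gives $\ch_2(\cQ_i(-a_iD_\infty))\cdot h^{n-2}=-\varepsilon_i$, that is,
$$\ch_2(\cQ_i)\cdot h^{n-2}=\tfrac12r_ia_i(x_i+y_i)-\varepsilon_i.$$
Put $X_j=\sum_{i\le j}r_ix_i$ and $Y_j=\sum_{i\le j}r_iy_i$. Summation by parts yields
$$\Theta(G)-\Theta(G^+)=\sum_i\varepsilon_i-\tfrac12\sum_{j<b}(a_j-a_{j+1})(X_j+Y_j).$$
As $\cF/\cF_j$ is torsion-free, $\cF_j$ restricts to a subsheaf of $\cF$ on $D_\infty$ and on $D_0$. Semistability gives $X_j\le0$ and $Y_j\le0$, and the inequality follows.

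Suppose that equality holds. If $b>1$, then $X_1=Y_1=0$. This gives $a_1=0$, which contradicts $\sum r_ia_i=0$. So $b=1$ and $a_1=\varepsilon_1=0$. Off a subset of codimension two of $\P$, the sheaf $\cF$ is then flat over $\P$ and satisfies $Rp_*\cF(-D_\infty)=0$. There it is trivial on the fibres, and so it is a pullback. Hence $\cF^{\vee\vee}=p^*\cG$ with $\cG$ reflexive, and $F^{\vee\vee}=\bigoplus_jH^0(\cG(j))$ is the required grading.
\end{proof}

\begin{theorem}\label{theo:stop}
Starting from a prepared system and taking successors, one reaches a final system after finitely many steps.
\end{theorem}

\begin{proof}
Suppose not, and let $G^{(l)}$ be the successive cones. By Lemmas \ref{lem:cones}(3) and \ref{lem:mono}, we may assume that $\Theta(G^{(l)})$ is constant. At each step $M=F^{\vee\vee}$ is then graded. The cones $G$ and $G^+$ are the submodules of top and lowest degree parts of $F\subset M$. Both have reflexive hull $M$, by the argument with initial ideals used in Lemma \ref{lem:CS}. So all the $G^{(l)}$ embed in one graded module $M$. Moreover,
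$$\dim G_{\le q}=\dim(F\cap M_{\le q})\le\dim\mathrm{pr}_{\le q}(F)=\dim G^+_{\le q}.$$
Equality for all $q$ would make $F$ a graded submodule of $M$. This is excluded by Proposition \ref{prop:step}(4).

Write $M$ as a quotient of a free graded module. Let $N_l$ be the initial monomial submodule of the preimage of $G^{(l)}$. Antichains of monomial ideals are finite \cite{Mac}. By noetherianity and Ramsey's theorem, any sequence of monomial ideals therefore has a non-increasing subsequence. Applying this in each coordinate, we find $l<l'$ with $N_l\supset N_{l'}$. Then $\dim G^{(l)}_{\le q}\ge\dim G^{(l')}_{\le q}$ for all $q$, a contradiction.
\end{proof}

\section{Growth of sections}\label{sec:analysis}

\subsection{Cone metrics in families}
Let $G=G(\gamma)$ be a stable cone over $\C$, with nonzero sheaf $\cG_a$. Take the Hermite--Einstein metric of $\cG_a^{\vee\vee}$ for the Fubini--Study form, pull it back to $\C^n\setminus0$, and multiply it by $|z|^{2a}$. This gives the {\it cone metric} $h$ on $G$, which is smooth where $\gamma\ne0$ (compare \cite{JSW,CS1}). It satisfies $\Lambda F_h=0$ for the Euclidean metric. An element of degree $q$ has a norm that is homogeneous of degree $q$. The metric induced on $\det\cG_a$ is a multiple of the Fubini--Study one, so we can normalise $h$ by $|\bigwedge_{i\in I}e_i|_h=|\gamma_I|$.

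We show that these metrics degenerate at most polynomially in an algebraic family. The proof combines limits of orthonormal sections, as in \cite{GSTW,CS3}, with Langton's uniqueness argument \cite{Lan}.

\begin{prop}\label{prop:poly}
Let $\cT$ be an irreducible variety and $\gamma:\cT\to\cZ$ a morphism. Assume that $G(\gamma)$ is a stable cone at the geometric generic point. After shrinking $\cT$ and embedding it as a closed subvariety of an affine space, all the cones $G(\gamma_t)$ are stable, and there is $C$ such that their cone metrics satisfy
$$\sup_{|z|=1}|e_i|_{h_t}\le(2+|t|)^C.$$
\end{prop}

\begin{proof}
Shrink $\cT$ so that the $G(\gamma_t)$ are the fibres of a graded module $G$ over $\C[\cT][z]$, with free graded pieces and with stable cones as geometric fibres. The norm of a homogeneous element is subharmonic. So in each degree, the sup norm and the $L^2$ norm on the unit sphere are equivalent, uniformly in $t$. Let $w(t)$ be the largest $L^2$ norm of the $e_i$.

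If the claim fails, there is a sequence with $w(t_\nu)\ge T_\nu^\nu$, where $T_\nu=2+|t_\nu|$. We may assume that the metrics converge as in Theorem \ref{theo:Uhl}, with limit $\cQ$. Take a non-principal ultrafilter on the indices $\nu$. Then $t\in\cT(O_T)$ and $w\notin O_T$.

Let $M\subset G\otimes\widehat K$ be the graded $\widehat O[z]$-module of elements of bounded norm. In each degree it is free on an orthonormal basis. Bounded holomorphic sections converge to sections of $\cQ$, which extend across the bad set by reflexivity. Their $L^2$ norms converge by dominated convergence. So $\overline M=M/\widehat\fm M$ embeds in $\bigoplus_qH^0(\cQ(q-a))$. It has the same Hilbert function as the fibres of $G$, and hence the same rank and slope as $\cQ$. Therefore $\overline M$ is a semistable cone.

Choose homogeneous elements $f_j\in M$ that generate $\overline M$ and include the $e_i/w$. Let $\beta_J=\gamma(f_J)$. Then $|\beta_J|=|\bigwedge_{j\in J}f_j|_h$. So $\beta$ has bounded coefficients, its limit $\bar\beta$ is nonzero, and $G(\bar\beta)=\overline M$. By Lemma \ref{lem:open}, the reduction $\beta'$ of $\beta$ modulo $\fm_T$ is good.

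The assignment $e_i\mapsto e_i/w$ induces a graded map $G\otimes(O_T/\fm_T)\to G(\beta')$. Some $e_i/w$ has norm one, so some minor involving it has nonzero limit. The map is therefore nonzero, and it is injective by Lemma \ref{lem:cones}(4). So some $w^{-r}\gamma_I$ is nonzero modulo $\fm_T$. As $\gamma_I$ has coefficients in $O_T$, we get $w\in O_T$, a contradiction.
\end{proof}

\begin{lem}\label{lem:interior}
Let $T\ge2$. Let $h$ be a metric on the trivial bundle over a Euclidean ball of radius $1/T$, with $\Lambda F_h=0$ and $T^{-1}\le h\le T$. Then the first two derivatives of $h$ at the centre are bounded by $T^C$, where $C=C(n,r)$.
\end{lem}

\begin{proof}
Put $\theta_j=h^{-1}\partial_jh$. Then $\nabla_{\bar l}\theta_j=-F_{j\bar l}$. The Bianchi identity and $\Lambda F_h=0$ give $\nabla^*\nabla\theta_j=0$, so $|\theta|_h^2$ is subharmonic. We also have $\sum\partial_j\bar\partial_j\,\mathrm{tr}\,h\ge T^{-1}|\theta|_h^2$. Integrating against a cutoff function and using the mean value inequality gives $|\theta|\le T^C$ on the half ball. The second derivatives follow from the elliptic estimates for $\sum\partial_j\bar\partial_jh=\sum\bar\partial_jh\,h^{-1}\partial_jh$.
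\end{proof}

\subsection{A Schwarz lemma}
Fix an ultrafilter as in Section \ref{sec:ultra}. For each value of the parameter, suppose given the following data on the unit ball $B\subset\C^n$:
\begin{itemize}
\item a K\"ahler form $\omega$, uniformly equivalent to the Euclidean one, with $|\omega(z)-\omega(0)|\le C|z|$;
\item a reflexive sheaf $\cE$ of rank $r$ with trivialised determinant, and an admissible metric $H$ with $|\Lambda_\omega F_H|\le C$;
\item sections $s_1,\dots,s_N$ of $\cE$ whose minors satisfy $|p_I|\le C$ on $B$.
\end{itemize}
Let $p_{I,j}$ be the homogeneous part of degree $j$ of $p_I$.

\begin{prop}\label{prop:schwarz}
Let $\lambda\in\widehat\fm\setminus\{0\}$ and let $\gamma\in\cZ(\C)$ be good. Assume that $p_{I,d_I}\to\gamma_I$, and that $p_{I,j}=O(|\lambda|^{d_I-j})$ for $j<d_I$. Put $T=\log(1/|\lambda|)$. Then there is $C$ such that
$$\sup_{|z|\le|\lambda|}|s_i|_H\le T^C|\lambda|^{d_i}\max_j\sup_B|s_j|_H.$$
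\end{prop}

\begin{proof}
Normalise the last maximum to be $1$. After a linear change of coordinates, bounded with bounded inverse, $\omega(0)$ is Euclidean. This preserves goodness and changes radii only by bounded factors. For $|\lambda|\le|z|\le1/C$ we have
\begin{equation}\label{eq:neck}
|p_I-p_{I,d_I}|\le C|z|^{d_I}\big(|z|+|\lambda|/|z|\big)^{1/m}.
\end{equation}

{\it Step 1: approximation by a sum of stable cones.} Choose a field $k\subset O_T$ as in Section \ref{sec:ultra}. Let $\gamma^\flat_I\in k[z]$ be congruent to $p_{I,d_I}$ modulo $\fm_T$. It is also the reduction of $t^{-d_I}p_I(tz)$ for $t=|\lambda|^{1/2}\in\fm_T$. So $\gamma^\flat$ satisfies the Pl\"ucker relations. It tends to $\gamma$, and hence it is a good point of $\cZ(k)$ by Lemma \ref{lem:open}.

Take a Jordan--H\"older filtration $0=G^0\subset\dots\subset G^b=G(\gamma^\flat)$ by saturated graded submodules, whose quotients are stable cones over $k$. For each $j<b$ choose homogeneous generators of $G^j$, and say that they have level $j$. They are $k[z]$-linear combinations of the $e_i$. Adjoin the same combinations to the $s_i$, and give the original sections level $b$. Let $j(I)$ be the sum of the levels in $I$, and put $j_0=\sum_jj\rk(G^j/G^{j-1})$.

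For the enlarged family, $\gamma^\flat_I=0$ when $j(I)<j_0$. Let $\gamma^0_I$ be $\gamma^\flat_I$ when $j(I)=j_0$, and zero otherwise. Up to a factor in $k^\times$, this is the product of the good vectors of the quotients. So $G(\gamma^0)=\bigoplus G^j/G^{j-1}$.

Let $c\ll c'$ be constants to be chosen, and put
$$\sigma=T^{-c},\qquad r_0=T^{c'}|\lambda|,\qquad r_1=T^{-c'}.$$
Multiply each section of level $j$ by $\sigma^j$, and call the resulting sections $t_i$. Up to a common factor their minors are $\sigma^{j(I)-j_0}p_I$. By \eqref{eq:neck}, for any given $C_1$ we can choose $c$ and then $c'\geq 1$ such that
\begin{equation}\label{eq:close}
|\sigma^{j(I)-j_0}p_I-\gamma^0_I|\le T^{-C_1}|z|^{d_I},\qquad|\omega(z)-\omega(0)|\le T^{-C_1}
\end{equation}
for $r_0/2\le|z|\le2r_1$. Cauchy's inequalities give similar bounds for the derivatives of the minors.

{\it Step 2: a comparison metric.} The quotients $G^j/G^{j-1}$ are defined over a finitely generated field $\C(\cT)\subset k$. The corresponding point of $\cT$ lies in every nonempty Zariski open set, and its coordinates are in $O_T$. So Proposition \ref{prop:poly} applies. The sum $h$ of the cone metrics on $G(\gamma^0)$ satisfies $|e_i|_h\le T^C$ and $|\bigwedge_{i\in I}e_i|_h\ge T^{-C}|\gamma^0_I|$ on the unit sphere.

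Let $Z=\{\gamma^0=0\}\cup\{0\}$. It is a cone of codimension at least two and of bounded degree. On the set $\{|z|=1,\ \dist(z,Z)\ge1/T\}$ we have $|\gamma^0|\ge T^{-C}$. Indeed, suppose that the value at a minimum point $z$ were in $\fm_T$. Then the point of $k^n$ congruent to $z$ would lie in $Z$, at distance less than $1/T$ from $z$.

Near each point of this set, Lemma \ref{lem:interior} thus applies to $h$ in a frame $(e_i)_{i\in I}$, with a power of $T$ in place of $T$. Let $\Pi$ be the orthogonal projection of the trivial bundle $V$ onto $\rad\gamma^0$, for the metric $g_0=\mathrm{diag}(|z|^{2d_i})$. Off $Z$, define a metric on $V$ by $|\xi|_g^2=|\xi|_h^2+|\Pi\xi|^2_{g_0}$. It is homogeneous, and it induces $h$ on the quotient. On the set above, $g$, $g^{-1}$ and the first two derivatives of $g$ are bounded by $T^C$. These constants do not depend on $c$ and $c'$.

Put $\Omega=\{r_0<|z|<r_1,\ \dist(z,Z)>|z|/T\}$. For $C_1$ large, the $t_i$ define a surjection $V\to\cE$ of bundles over $\Omega$. The mean curvature $\Lambda_\omega F$ of a quotient metric is a rational expression in $\omega$ and in the $2$-jets of $g$ and of the ratios of the minors. Here all its terms and inverse denominators are bounded by powers of $T$, after rescaling to $|z|=1$. It vanishes for $\gamma^0$ and the Euclidean form. So by \eqref{eq:close} we can fix $C_1$, $c$ and $c'$ such that the metric $h'$ induced by $g$ on $\cE$ satisfies
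$$|\Lambda_\omega F_{h'}|\le T^{-1}|z|^{-2}\quad\text{on }\Omega.$$

{\it Step 3: the maximum principle.} Put $\varrho^2=|z|^2+r_0^2$ and
$$u_0=\log\sum_i\varrho^{-2d_i}|t_i|_H^2,\qquad u_1=\log\mathrm{tr}(h'^{-1}H).$$
Both functions are logarithms of squared norms of the map $V\to\cE$, for the metrics $\mathrm{diag}(\varrho^{2d_i})$ and $g$ on $V$. So $|u_1-u_0|\le\kappa$ on $\Omega$, where $\kappa=C\log T$. By \eqref{eq:bochner},
$$\Delta_\omega u_0\ge-C\varrho^{-2}\ \text{ on }\{|z|<r_1\},\qquad\Delta_\omega u_1\ge-CT^{-1}\varrho^{-2}\ \text{ on }\Omega.$$

Take a cutoff function $\chi=\chi_1(|z|/r_0)\chi_2(z/|z|)$. Here $\chi_1$ increases from $0$ to $1$ on $[2,4]$. The factor $\chi_2$ vanishes within distance $2/T$ of $Z$, equals $1$ beyond distance $4/T$, and satisfies $|\nabla^j\chi_2|\le CT^j$ for $j\le2$. Define
$$u=\max\big(u_0,\ u_1+2\kappa(2\chi-1)\big)\ \text{ on }\Omega,\qquad u=u_0\ \text{ off }\Omega.$$
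Then $u=u_0$ where $\chi<1/4$, and $u=u_1+2\kappa$ where $\chi>3/4$. Also $u_0\le u\le u_0+3\kappa$. Hence $\Delta_\omega u\ge-f$ on $\{|z|<r_1\}$, with
$$f=C\varrho^{-2}\big(T^{-1}+\kappa\,\mathbf 1_{\{|z|\le4r_0\}}+\kappa T^2\,\mathbf 1_{\mathcal N}\big),\qquad\mathcal N=\{|z|\ge r_0,\ \dist(z,Z)\le4|z|/T\}.$$
Since $Z$ has real codimension at least four and bounded degree, $\mathcal N$ occupies a proportion $O(T^{-4})$ of each sphere.

The Green function of $\Delta_\omega$ on the ball is at most $C|y-z|^{2-2n}$ \cite{LSW}. Let $|y|\le r_0/2$. The middle term of $f$, and the whole region $|z|\le r_0$, contribute $O(\kappa)$ to the Green potential of $f$ at $y$. The remaining terms contribute $O(T^{-1}+\kappa T^{-2})$ on each of $O(T)$ dyadic shells. The potential is therefore $O(\log T)$.

The function $u$ is bounded above, and $u\le C\log T$ near $|z|=r_1$. The maximum principle gives $u_0(y)\le C\log T$. This means that $|t_i(y)|_H\le T^Cr_0^{d_i}$, which is the required estimate.
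\end{proof}

\section{Proof of the main result}\label{sec:proof}

\subsection{Finitely many frames}
Fix $o\in\Sigma$ and one or two admissible metrics $H$ near $o$, each with its own K\"ahler form. Let $A$ be the local ring of $X$ at $o$. We take the algebraic local ring in the projective case, and the analytic one otherwise. Trivialise $\det\cE$, and fix a basis $\mathbf e$ of $\cE_o\otimes\Frac A$.

For $a\in\mathrm{GL}_r(\C)$, let $H_a(x)$ be the metric on the fibre at $x$ for which $\mathbf e(x)a$ is orthonormal. For two metrics on a vector space, let $\delta(H,H')$ be the least $c$ with $e^{-c}H\le H'\le e^cH$. This is a distance.

\begin{prop}\label{prop:frames}
There are a neighbourhood $U$ of $o$, an element $q\in A\setminus\{0\}$, a monic squarefree polynomial $\Phi$ over $A[1/q]$, and a constant $C$, with the following property. For each $x\in U$ with $q(x)\ne0$ there is an invertible matrix $a$, whose entries are roots of $\Phi_x$, such that each of the given metrics satisfies
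\begin{equation}\label{eq:frames}
\delta(H(x),H_a(x))\le C\log L(x).
\end{equation}
\end{prop}

\begin{proof}
Choose generators $s_i$ of $\cE_o$ as in Lemma \ref{lem:CS}, with minors $p_I$. These minors vanish simultaneously exactly on $\Sigma$. Scale the coordinates so that all our data are defined on the ball of radius $3$ about $o$.

Let $\fU$ be an ultrafilter on $X$ that contains all neighbourhoods of $o$ and all the sets $\{q\ne0\}$ with $q\in A\setminus\{0\}$. Evaluation at $x$ embeds $\Frac A$ in $\widehat K$. Let $K$ be its algebraic closure in $\widehat K$, and let $O=K\cap\widehat O$.

Taylor expansion $f\mapsto f(x+z)$ is a ring homomorphism $A\to O[[z]]$. Its reduction modulo $\fm$ is Taylor expansion at $o$. It sends nonzero elements to units of $K[[z]]$. So $\cE_o\otimes K[[z]]\simeq K[[z]]^r$, and we can choose this isomorphism to respect determinants. By Lemma \ref{lem:CS}, the $s_i$ become a prepared system $s^{(0)}$.

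Theorem \ref{theo:stop} provides successors $s^{(1)},\dots,s^{(b)}$, with scales $\lambda_1,\dots,\lambda_b$, such that $s^{(b)}$ is final. Put $\rho_l=\lambda_1\cdots\lambda_l$. By Proposition \ref{prop:step}(1) we have $|\rho_b|^{1/m}\ge c\max_I|p_I(x)|$. \L ojasiewicz's inequality then gives
\begin{equation}\label{eq:scales}
\log(1/|\lambda_l|)\le CL(x)\quad\text{for all }l.
\end{equation}

By construction, each $s^{(l)}_i$ is a combination of the $s_j(x+\rho_lz)$ with coefficients in $\rho_l^{-M}O[z]$, for some integer $M$. So it is an actual section, over the unit ball $B$, of the pullback of $\cE$ by $z\mapsto x+\rho_lz$. We equip this pullback with $H$, and $B$ with the pullback of $|\rho_l|^{-2}\omega$.

The minors of $s^{(l)}$ are bounded on $B$. Indeed, replacing each $p_J(x+\rho_lz)$ by its Taylor polynomial of degree $rM$ changes them by a bounded function. What remains is a polynomial of fixed degree. Its coefficients are bounded, by Cauchy's inequalities and because the minors lie in $O[[z]]$.

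After the change of generators in Proposition \ref{prop:step}, the other hypotheses of Proposition \ref{prop:schwarz} hold with $\lambda=\lambda_{l+1}$. They follow from (P1) and the integrality of $p'$. Changes of generators and adjunctions have bounded coefficients. So by \eqref{eq:scales},
$$\max_i\sup_B|s_i^{(l+1)}|_H\le L(x)^C\max_i\sup_B|s_i^{(l)}|_H.$$
The supremum is bounded for $l=0$, by Theorem \ref{theo:BS}(1).

As $s^{(b)}$ is final, $r$ of the vectors $s_i^{(b)}(0)$ have determinant bounded away from zero. Their norms are at most $L(x)^C$. So the eigenvalues of their Gram matrix lie between $L(x)^{-C}$ and $L(x)^C$. These vectors form a frame $\mathbf ea$ with $a\in\mathrm{GL}_r(K)$, and \eqref{eq:frames} holds on a member of $\fU$. The entries of $a$ are roots of a polynomial $\Phi$ over $\Frac A$.

Now consider three kinds of subsets of $X$: the complements of neighbourhoods of $o$; the complements of the sets $\{q\ne0\}$; and, for each $\Phi$ and $C$, the set of $x$ where \eqref{eq:frames} holds for some matrix of roots of $\Phi_x$. We have shown that every ultrafilter on $X$ contains one of these sets. So finitely many of them cover $X$. We conclude by taking the product of the corresponding elements $q$, enlarged to clear denominators, and the squarefree part of the product of the polynomials $\Phi$.
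\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:compare}]
Apply Proposition \ref{prop:frames} to $H$ and $H'$. It gives $\delta(H,H')\le2C\log L$ on $U\setminus\{q=0\}$, and hence on $U\setminus\Sigma$ by continuity.
\end{proof}

\subsection{Blow-ups}
It remains to show that, after blowing up, a single frame works near each point.

\begin{proof}[Proof of Theorem \ref{theo:main}]
By Theorems \ref{theo:compare} and \ref{theo:BS}(2), it is enough to treat one admissible metric $H$.

{\it Step 1: the modification.} Fix $o\in\Sigma$ and apply Proposition \ref{prop:frames}. Let $a_1,\dots,a_J$ be the invertible matrices whose entries are roots of $\Phi$ in a splitting field. Let $\mathcal S$ be the finite set of nonzero elements among the following: the differences of roots, the $\det a_j$, the entries of all the $a_j^{-1}a_k$, and the differences of these entries. Enlarge $q$ so that the elements of $\mathcal S$ and their inverses are integral over $A[1/q]$, so that $\Sigma\subset\{q=0\}$ near $o$, and so that $\mathbf e$ is a frame off $\{q=0\}$. Only finitely many elements of $A$ are involved. We shrink $U$ so that they are all defined on it.

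In the analytic case, let $\pi$ be a log resolution of $q$ and of the ideal of $\Sigma$ over a neighbourhood of $o$. In the projective case, cover $\Sigma$ by finitely many such sets $U$. Let $\pi$ be a log resolution of the ideal of $\Sigma$ and of the divisors of the corresponding rational functions $q$.

{\it Step 2: monomial distances.} Near a point of $D$, choose coordinates with $\{\pi^*q=0\}=\{y_1\cdots y_l=0\}$ and $D=\{y_1\cdots y_e=0\}$, where $1\le e\le l$. Pass to the cover $y_i=w_i^M$ for $i\le l$, with $M=(\deg\Phi)!$. There the roots of $\Phi$ are single valued and meromorphic. Every element of $\mathcal S$ is a unit times a Laurent monomial in $w_1,\dots,w_l$.

If two functions and their difference have this form, then one divides the other \cite[Lemma 4.7]{BM}. So the entries of the $a_j^{-1}a_k$ are totally ordered by divisibility. Put $t_i=-\log|w_i|$, $\tau=t_1+\dots+t_e$ and $H_j=H_{a_j}$. On a small polydisc we get
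$$\delta(H_j,H_k)=\psi_{jk}(t)+O(1),$$
where $\psi_{jk}$ is a linear form with non-negative integer coefficients. Also $L$ is comparable to $\tau$. So off $\{w_1\cdots w_l=0\}$,
\begin{equation}\label{eq:min}
\min_j\delta(H,H_j)\le C_1\log\tau.
\end{equation}

{\it Step 3: one frame suffices.} Let $\Omega$ be the part of the polydisc where $t_i\ge3C_1\log\tau$ for all $i\le l$. We shrink the polydisc so that $\tau$ is large. Then $\Omega$ is stable under $t\mapsto t+s(1,\dots,1)$ for $s\ge0$. Any two such rays are joined in $\Omega$ by a segment when $s$ is large. So $\Omega$ is connected.

The condition $\psi_{jk}=0$ is an equivalence relation. Inequivalent indices satisfy $\delta(H_j,H_k)>2C_1\log\tau$ on $\Omega$. For each class, consider the subset of $\Omega$ where some index of that class satisfies the bound in \eqref{eq:min}. These subsets are closed and disjoint, and they cover $\Omega$. Hence a single index $j$ satisfies $\delta(H,H_j)=O(\log\tau)$ on all of $\Omega$.

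Now start from any point off $\{w_1\cdots w_l=0\}$, and follow the path $t+s(1,\dots,1)$ for $0\le s\le6C_1\log\tau$. It ends in $\Omega$. Along it, $\log\tau$ at most doubles and each $\psi_{jk}$ changes by $O(\log\tau)$. By \eqref{eq:min}, the continuous function $\delta(H,H_j)$ stays within $O(\log\tau)$ of the $J$ numbers $\psi_{jk}(t)$. Its range is therefore an interval of length $O(\log\tau)$. Thus $\delta(H,H_j)=O(\log\tau)$ everywhere.

{\it Step 4: descent.} The metric $H$ is invariant under the deck group $(\Z/M)^l$. So the matrices relating the frame $\mathbf ea_j$ to its translates are $O(\tau^C)$, and so are their inverses. They therefore extend holomorphically and invertibly. The group thus acts on the trivial bundle spanned by $\mathbf ea_j$. By averaging, this bundle has a frame $f_1,\dots,f_r$ of eigensections near the origin.

Choose $\alpha_{ij}\in\frac1M\Z\cap[0,1)$ such that $v_j=\prod_{i\le l}w_i^{M\alpha_{ij}}f_j$ is invariant. Then \eqref{eq:main} holds off $\{y_1\cdots y_l=0\}$, with the product taken over $i\le l$.

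Off $D$, the metric $\pi^*H$ is smooth and $L$ is locally bounded. So $v_j$ extends holomorphically there. For $i>e$ it vanishes along $\{y_i=0\}$ to order exactly $\alpha_{ij}$, which forces $\alpha_{ij}=0$. By continuity, the $v_j$ form a frame and \eqref{eq:main} holds everywhere off $D$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:arcs}]
We may assume that $c(0)\in\Sigma$. After a finite base change the arc lifts to $X'$, and it meets $D$ only at $t=0$. The coordinates of $s$ in the frame $(v_j)$ have polynomial growth, by \eqref{eq:main} and Theorem \ref{theo:BS}(1). So they are meromorphic along $D$, and \eqref{eq:main} gives the result.
\end{proof}

\subsection{Examples}\label{sec:examples}

\begin{example}
Let $\cE$ be the cokernel of $(z_1,z_2,f)$, with $\lambda$ and $\mu$ as in \eqref{eq:example}. It has generators $s_1,s_2,s_3$ whose minors are, up to sign, $p_{12}=f$, $p_{13}=z_2$ and $p_{23}=z_1$. Let $x\to0$ along any ultrafilter on the complement of $\Sigma$, and evaluate $\lambda$ and $\mu$ at $x$.

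Take the weights $(1,1,0)$. The sheaf of the first cone is an extension of the ideal of $\{z_1=z_2=0\}$ by $\cO$, so it is semistable. Proposition \ref{prop:schwarz} applies on the ball centred at $x$, with scale $\lambda$. The new minors are
$$f(x+\lambda z)/\lambda^2,\qquad x_2/\lambda+z_2,\qquad x_1/\lambda+z_1.$$
If $\mu$ does not tend to zero, this system is final.

If $\mu\to0$, then $\lambda=|df(x)|$, and the linear parts of the three minors have independent limits. With the weights $(\frac12,\frac12,\frac12)$ they define the cokernel of a map $\cO(-1)\to\cO^3$, which is stable of slope $\frac12$. Proposition \ref{prop:schwarz} applies again, with scale $\mu$.

In both cases the vectors $s_1/(\lambda\sqrt\mu)$, $s_2/(\lambda\sqrt\mu)$ and $s_3/\sqrt\mu$ have norm at most $L^C$ at $x$, and their largest minor has modulus one. This holds for every ultrafilter, so it holds near $0$ with a uniform $C$. Therefore $H$ agrees with the quotient of $\mu\cdot\mathrm{diag}(\lambda^2,\lambda^2,1)$ up to $L^{\pm C}$.

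For instance, let $f=z_3^k$ with $k\ge2$. The section $s_1$ has degree $1$ in the tangent cone. Along the $z_3$-axis, however, its norm is $|z_3|^{k/2}$ up to logarithmic factors.
\end{example}

\begin{example}
Take $n=3$ and $f=z_3^2$, so that $\cE$ and its model metric are homogeneous. Let $H$ be an admissible Hermite--Einstein metric on a Euclidean ball, obtained by solving a Dirichlet problem \cite{Don,BS}.

Suppose that $H$ were uniformly equivalent to the model. By Lemma \ref{lem:interior} and elliptic regularity, its rescalings would subconverge smoothly on $\C^3\setminus0$ to a metric on $\cE$. But by \cite{CS1,CS3} the tangent cone of $H$ is flat, whereas $\cE$ is not free. This is a contradiction.

Any two models satisfying \eqref{eq:main} are uniformly equivalent: on a common branched chart, their orthonormal frames differ by an invertible holomorphic matrix, as in Step 4 above. So the factor $L^C$ in Theorem \ref{theo:main} cannot be replaced by a constant.
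\end{example}

\end{document}
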